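\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{Conj}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$\mathrm{(\alph*)}$,leftmargin=8mm}

\def\bbC{\mathbb{C}}\def\bbG{\mathbb{G}}\def\bbQ{\mathbb{Q}}
\def\bbY{\mathbb{Y}}\def\bbZ{\mathbb{Z}}\def\bbH{\mathbb{H}}
\def\fM{\mathfrak{M}}\def\fX{\mathfrak{X}}\def\fL{\mathfrak{L}}
\def\fP{\mathfrak{P}}\def\fn{\mathfrak{n}}
\def\cB{\mathcal{B}}\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}\def\cJ{\mathcal{J}}\def\cK{\mathcal{K}}
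\def\cS{\mathcal{S}}\def\cV{\mathcal{V}}
\def\bw{\mathbf{w}}\def\mo{\mathbf{g}}\def\sfc{\mathsf{c}}
\def\Y{\mathrm{Y}}\def\Wi{W^{\mathrm{in}}}\def\Wo{W^{\mathrm{out}}}
\def\inv{\mathrm{inv}}\def\op{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\stab}{stab}

\title[Hall algebras of quivers with potential and Yangians]
{Cohomological Hall algebras of quivers with potential and their Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomological Hall algebra $\Y$ of an arbitrary quiver with potential is shown to be isomorphic to the algebra generated by the matrix coefficients of the critical stable envelopes. For a symmetric quiver and any shift, we prove that the Yangian has a triangular decomposition whose halves are $\Y$ and its compactly supported version. We also prove the conjecture of Cao, Okounkov, Zhou and Zhou that the positive half of the Lie algebra of this Yangian is the BPS Lie algebra.
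\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A quiver $Q$ with a potential $f$ and a framing $\bw$ determine, for each dimension vector $v$, a smooth variety $\fM(v,\bw)$ with a regular function. Let $F_\bw$ be the sum over $v$ of the equivariant vanishing cycle cohomology groups of these varieties. If $Q$ is a tripled quiver with its canonical cubic potential, then for suitable framings $F_\bw$ is the cohomology of Nakajima's quiver varieties. Other choices lead to the Hilbert scheme of points of $\bbC^3$, or to noncommutative Hilbert schemes.

Two algebras act on $F_\bw$. The cohomological Hall algebra $\Y$ of \cite{KS} acts by Hecke correspondences. The Yangian $\bbY$ is built from stable envelopes. It was defined in \cite{MO} for Nakajima varieties and in \cite{COZZ1}, \cite{COZZ2} for symmetric quivers with potential. In the tripled case, Schiffmann and Vasserot embedded $\Y$ in the positive half of $\bbY$ \cite[thm.~B]{SV17} and conjectured that the two are equal. This was proved, together with integral versions, in \cite{BD} and \cite{SV23}. See \cite{N}, \cite{Z} for K-theoretic analogues. The proofs in \cite{SV17}, \cite{BD}, \cite{SV23} rely on descriptions of generators of $\Y$ which are not available for other potentials.

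Our purpose is to carry out the comparison for every quiver with potential. We first recall what is known on each side. We work equivariantly for a torus $T$, over the fraction field $K$ of $\Bbbk=H^*_T$.

\smallskip
\emph{Cohomological Hall algebras.}
The algebra $\Y$ is the vanishing cycle cohomology of the stack of representations of $Q$. A variant $\Y^c$ is obtained by using the potential $-f$ and supports which are compact in the coarse moduli space. It acts on the dual of $F_\bw$. Let $\sfc$ be the first Chern class of the tautological bundle. The following is due to Davison and Meinhardt \cite{DM}, see \S\ref{sec:BPS}.

\begin{thmA}
If $Q$ is symmetric, then $\Y$ contains a Lie subalgebra $\fn$, the BPS Lie algebra, such that the symmetrized product is an isomorphism $\Sym(\fn[\sfc])\simeq\Y$. The same holds for a Lie subalgebra $\fn^c\subset\Y^c$.
\end{thmA}

\emph{Yangians.}
For a symmetric quiver, stable envelopes give an $R$-matrix on $F_{\bw_1}\otimes F_{\bw_2}$. Its matrix coefficients in the first factor generate an algebra $\bbY$ acting on the second one. This algebra depends on the \emph{shift} $\mu\in\bbZ^I$, which is the difference between the numbers of outgoing and incoming arrows of $\bw_2$. It is defined in \cite{COZZ2} for $\mu\leqslant 0$, where it is shown to receive a map from a double of the spherical nilpotent Hall algebra. For $\mu=0$ the classical $R$-matrix yields a Lie algebra $\mo$. The following is conjectured in \cite[\S4.3]{COZZ2}.

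\begin{Conj}
For every symmetric quiver with potential, the positive half $\mo_+$ of $\mo$ is the BPS Lie algebra.
\end{Conj}

The corresponding statement for $\Y$ and $\bbY$ is recorded as an expectation in \cite{JKL}.

\smallskip
\emph{Main result.}
The $R$-matrix makes sense for all shifts, and it has a Gauss decomposition $R=R^-R^0R^+$. The factor $R^+$ is the normalized stable envelope, and it is defined even if $Q$ is not symmetric. Let $\bbY_-$, $\bbY_0$, $\bbY_+$ be the algebras generated by the matrix coefficients of the three factors. The algebra $\bbY_0$ is commutative and consists of tautological classes. We prove the following in Theorem \ref{T:main}.

\begin{thmB}
Let $(Q,f)$ be any quiver with potential and let $\mu\in\bbZ^I$.
\begin{enumerate}
\item The action on the spaces $F_\bw$ is an algebra isomorphism $\Y\simeq\bbY_+$.
\item If $Q$ is symmetric, then $\bbY_-\simeq(\Y^c)^\op$ and the multiplication is an isomorphism
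$$(\Y^c)^\op\otimes\bbY_0\otimes\Y\simeq\bbY.$$
\item If $Q$ is symmetric, these maps identify $\fn$ with $\mo_+$ and $\fn^c$ with $\mo_-$. In particular, the conjecture holds.
\end{enumerate}
\end{thmB}

The only assumption is that there are enough auxiliary framings $\bw_1$, see \S\ref{sec:Y}. It can be met as soon as $T\neq\{1\}$, even if $T$ acts trivially on $Q$. No purity or properness is required. Theorem \ref{T:int} refines (a) and (c) over $\Bbbk$. The triangular decomposition is proved over $K$ only. The Yang--Baxter equation is not used, and we do not claim it outside the range covered by \cite{COZZ2}.

The main step is to write the stable envelope as a matrix with entries in $\Y$, independent of the second framing. Modulo products, one row of this matrix can be computed, and it already generates $\Y$. Thus no generators of $\Y$ have to be known in advance. The BPS Lie algebra is needed only for (c).

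Several ingredients come from earlier work. The relation between stable envelopes, Hall products and BPS classes is due to \cite{BD}, and to \cite{COZZ1} in the critical setting. The use of the vacuum row of the $R$-matrix goes back to \cite{MO}. The map $\delta$ of \S\ref{sec:stab} is a component of Davison's localized coproduct \cite{D}, in the vertex form of \cite{JKL}. For $f=0$, the degree bounds in Lemma \ref{L:BPS} are in \cite{JN}.

\smallskip
\emph{Examples.}
For a tripled quiver, dimensional reduction identifies $\Y$ with the preprojective Hall algebra, and the stable envelopes with those of \cite{MO}, see \cite{COZZ1}. With Nakajima's framings, Theorem B(a) is then the isomorphism conjectured in \cite{SV17}.

If $Q$ is symmetric and $f=0$, the dimension of the root space $\mo_+(v)$ is the total dimension of the intersection cohomology of the coarse moduli space if there are simple representations of dimension $v$, and it is zero otherwise. For the quiver with one vertex and two loops, these are the Donaldson--Thomas invariants $1,1,1,2,5,\dots$ computed in \cite{R12}.

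\smallskip
\emph{Plan of the paper.}
Section 2 fixes the notation and collects the results that we quote. In Section 3 we construct the stable envelope and define $\bbY$. Section 4 contains the main theorem and its proof.

\section{Reminder on quivers with potential}

\subsection{Generalities}
Varieties are complex and cohomology has rational coefficients. For a function $f$, let $\phi_f$ be the sum over $t\in\bbC$ of the vanishing cycle functors of $f-t$. It is normalized to be perverse exact, with $\phi_0$ the identity. If $X$ is a smooth $T$-variety or quotient stack and $f$ is invariant, set $H_T(X,f)=H^*_T(X,\phi_f\bbQ)$.

We use the standard operations on these groups, see \cite{KS}, \cite{D}, \cite{COZZ1}: pullback, proper pushforward, cap product with cohomology classes, the Thom--Sebastiani product, and the cup product $H_T(X,-f)\otimes H_T(X,f)\to H^*_T(X)$. They are compatible with supports. A \emph{support} is a closed semialgebraic subset which is invariant under a maximal compact subgroup. After tensoring with $K$, the Thom--Sebastiani product is an isomorphism. Further, if $X$ is a variety, the pairing $(b,a)=\int b\cup a$ identifies the compactly supported version of $H_T(X,-f)\otimes K$ with the dual of $H_T(X,f)\otimes K$.

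Let $A\subset T$ be a subtorus and let $\iota:X^A\to X$ be the fixed locus of a smooth variety, with normal bundle $N_X$. Over $K$ the map $\iota^*$ is invertible and $\iota^*\iota_*=\eu(N_X)$. So, for a proper equivariant map $p:P\to X$ of smooth varieties, we have
\begin{equation}\label{loc}
\iota^*p_*(a)=p^A_*\Big(\frac{\eu(N_X)}{\eu(N_P)}\cap\iota^*a\Big),\qquad
(b,a)=\big(\iota^*b,\ \eu(N_X)^{-1}\cap\iota^*a\big).
\end{equation}
The second formula holds whenever the supports of $a$ and $b$ meet in a compact set.

\subsection{Quiver varieties}
Let $Q=(I,\Omega)$ be a finite quiver. The torus $T$ scales the arrow $h:h'\to h''$ by a character $t_h$, and $f$ is a $T$-invariant potential. Set
$$\langle v,v'\rangle=v\cdot v'-\sum_{h\in\Omega}v_{h'}v'_{h''},\qquad |v|=\sum_{i\in I}v_i.$$
The quiver is \emph{symmetric} if this form is symmetric. We write $v'<v$ if $v'_i\leqslant v_i$ for all $i$ and $v'\neq v$.

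Let $\Wi$, $\Wo$ be finite dimensional $I$-graded $T$-modules. A framed representation is a representation of $Q$ on an $I$-graded space $V$, with graded maps $\Wi\to V$ and $V\to\Wo$. Each path of $Q$ gives a \emph{path map} $\Wi\to\Wo$. A \emph{framing} $\bw$ consists of $\Wi$, $\Wo$ and a $T$-invariant function $f_\bw$, such that $f_\bw-f$ is a polynomial without constant term in the entries of the path maps. Its \emph{shift} is $\dim\Wo-\dim\Wi\in\bbZ^I$. It is \emph{symmetric} if its shift is zero. The sum of two framings has the potential $f_{\bw}+f_{\bw'}-f$.

Let $\fX(v,\bw)$ be the stack of framed representations of dimension $v$, and let $\fM_0(v,\bw)$ be its affine coarse moduli space. The functions on $\fM_0(v,\bw)$ are generated by the traces of cycles and the entries of path maps. A framed representation is \emph{stable} if it is generated by the image of $\Wi$. The stable ones form a smooth variety $\fM(v,\bw)$, with a projective map $\pi$ to $\fM_0(v,\bw)$ and tautological bundles $\cV_i$. We omit $\bw$ from the notation when it is zero.

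A framing may carry a \emph{flavor torus} $A$, which acts on $\Wi$, $\Wo$, preserves $f_\bw$ and acts trivially on $Q$. In that case $T$ is replaced by $T\times A$ and $K$ by the corresponding field of fractions. The framing $\bw(u)$ is obtained from $\bw$ by adding a flavor torus $\bbG_m$ which acts by scalars, with equivariant parameter $u$. Likewise $z(u)$ is the twist of a representation $z$.

We orient $\Hom_I(V,\Wo)$ by its conjugate complex structure, so that its Euler class is that of $\Hom_I(\Wo,V)$. This only changes pushforwards and pairings by signs. For representations $z_1$, $z_2$ framed by $\bw_1$, $\bw_2$, let $\eu(z_1,z_2)$ be the Euler class of the virtual bundle
\begin{equation}\label{eu}
\sum_h\Hom(V_{1,h'},V_{2,h''})\otimes t_h-\Hom_I(V_1,V_2)+\Hom_I(\Wi_1,V_2)+\Hom_I(\Wo_2,V_1).
\end{equation}
It is multiplicative in each variable.

\subsection{Hecke operators}
Set
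$$\Y_\bw(v)=H_T(\fX(v,\bw),f_\bw)\otimes K,\qquad F_\bw(v)=H_T(\fM(v,\bw),f_\bw)\otimes K.$$
We call $v$ the \emph{weight}. Let $\Y_\bw$, $F_\bw$ be the sums over all weights, and write $\Y=\Y_0$ for the zero framing. Define $\Y^c_\bw$, $F^c_\bw$ in the same way, using $-f_\bw$ and supports which lie over compact subsets of $\fM_0(v,\bw)$. The space $F^c_\bw(v)$ is finite dimensional and dual to $F_\bw(v)$. The symbol $\#$ stands for $\emptyset$ or $c$.

Let $\fP$ be the smooth variety of short exact sequences
$$0\to y\to z^+\to z\to 0,$$
where $y$, $z$, $z^+$ are framed by $\bw'$, $\bw''$, $\bw'\oplus\bw''$ and $z^+$ is stable. Then $z$ is stable. The map $p$ which sends the sequence to $z^+$ is proper, and its virtual normal bundle has the Euler class $\eu(y,z)$. Pulling back to $\fP$ and pushing forward by $p$ gives an operation
$$\Y_{\bw'}\otimes F_{\bw''}\to F_{\bw'\oplus\bw''},\qquad \xi\otimes a\mapsto\xi\bullet a.$$
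For $\bw''=0$ it is the restriction to the stable locus. For $\bw'=0$ it is an action of the cohomological Hall algebra $\Y$, whose product is defined by the same correspondence on stacks. In the same way $\Y^c$ acts on $F^c_\bw$. As operators, we have
\begin{equation}\label{smash}
[\,\ch_l(\cV_i)\,,\,\xi\,]=\ch_l(V_i)\cap\xi,\qquad\xi\in\Y^\#.
\end{equation}
Let $|\bw\rangle$ be the unit class of the point $\fM(0,\bw)$, and set $\ev_\bw(\xi)=\xi\bullet|\bw\rangle$.

\begin{lemma}\label{L:loc}
Let $\bw'=\bigoplus_{s}\bw'_s$ and $\bw''=\bigoplus_{s}\bw''_s$. Assume that a subtorus $A$ of the flavor torus acts on the summands $\bw'_s\oplus\bw''_s$ by pairwise distinct characters. Then
$$\iota^*(\xi\bullet a)=\sum(\bullet\times\dots\times\bullet)\Big(\prod_{s\neq t}\eu(y_s,z_t)\cap\big(\xi|_{\bigoplus_sy_s}\times\iota^*a\big)\Big).$$
Here $y_s$, $z_s$ are framed by $\bw'_s$, $\bw''_s$, and the sum is over the dimensions of the $y_s$. The same holds with supports.
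\end{lemma}

\begin{proof}
A stable representation fixed by $A$ is a direct sum of stable representations framed by the $\bw'_s\oplus\bw''_s$, and a fixed subrepresentation splits accordingly. So $\fP^A$ is a union of products of the correspondences $\fP_s$. The moving part of the virtual normal bundle of $p$ has the Euler class $\prod_{s\neq t}\eu(y_s,z_t)$. Now apply \eqref{loc}.
\end{proof}

The twist $y\mapsto y(u)$ gives a map $\tau_u:\Y^\#\to\Y^\#[u]$. It is the exponential of $u\partial$ for a locally nilpotent operator $\partial$, whose kernel we denote by $\Y^{\#,\inv}$. Set $\sfc=\sum_ic_1(V_i)$. We have $[\partial,\sfc]=|v|$ on $\Y^\#(v)$. Hence
\begin{equation}\label{inv}
\Y^\#(v)=\bigoplus_{l\geqslant0}\sfc^l\,\Y^{\#,\inv}(v),\qquad v\neq0.
\end{equation}
For a symmetric framing $\bw$, set $\hbar_\bw=\big(c_1(\Wo_i)-c_1(\Wi_i)\big)_{i\in I}\in K^I$ and
$$\psi_\bw(u)=\frac{\eu\Hom_I(\Wo(u),V)}{\eu\Hom_I(\Wi(u),V)}=1+\sum_{l\geqslant0}\psi_{\bw,l}\,u^{-l-1}.$$
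Taking the logarithm, we find that
\begin{equation}\label{psi}
\psi_{\bw,l}=l!\sum_i\hbar_{\bw,i}\ch_l(V_i)+\cdots,
\end{equation}
where the dots are a polynomial in the classes $\ch_k(V_i)$ of degree $<l$, with $\ch_k$ counted in degree $k$. In particular $\psi_{\bw,0}=\hbar_\bw\cdot v$.

\subsection{The BPS Lie algebra}\label{sec:BPS}
Let $\cJ(v,\bw)$ be the direct image to $\fM_0(v,\bw)$ of the constant sheaf of $\fX(v,\bw)$, in the $T$-equivariant derived category. It is a sum of shifted semisimple perverse sheaves, and this direct image commutes with vanishing cycles \cite[\S4.1]{DM}. So $\Y^\#_\bw(v)$ and $F^\#_\bw(v)$ are obtained from $\cJ(v,\bw)$ and $\pi_*\bbQ$ by applying $\phi_{\pm f_\bw}$, then equivariant cohomology with the relevant supports.

The results which we quote are statements about these complexes, so they hold for all potentials and both values of $\#$. They hold $T$-equivariantly because forgetting the equivariance is conservative, and is fully faithful on perverse sheaves. See also \cite{BD}.

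\begin{proposition}\label{P:DM}
Let $Q$ be arbitrary.
\begin{enumerate}
\item The restriction $\Y^\#_\bw\to F^\#_\bw$ is onto.
\item If $0\neq\xi\in\Y^\#(v)$, then $\ev_\bw(\xi)\neq0$ if $\Wo=0$ and all the $\Wi_i$ are large enough.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the restriction $\cJ(v,\bw)\to\pi_*\bbQ$. Both sides are sums of shifted semisimple perverse sheaves. The map is onto on perverse cohomology, because the long exact sequences of the Harder--Narasimhan stratification split by purity, see \cite[thm.~B]{DM} and its proof. So it has a section, which gives (a). In the situation of (b), it induces the map $\ev_\bw$, and it is invertible in a range of perverse degrees which grows with $\Wi$ \cite[\S4.1]{DM}. So it is split injective on the corresponding truncation of $\cJ(v)$.
\end{proof}

Now let $Q$ be symmetric. We use the following \emph{sign rule}. The exchange of two elements of weights $v,v'$ and cohomological degrees $k,k'$ produces the sign
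$$(-1)^{kk'+\langle v,v'\rangle}.$$
Commutators, symmetric algebras, opposite algebras, transposes and tensor products of operators are formed with this rule. The sign twist of \cite{DM} turns it into the Koszul rule, and turns our Lie algebras into Lie superalgebras.

Given a symmetric framing $\bw$, let $\tilde Q$ be the symmetric quiver with an extra vertex $\infty$, and with arrows from and to $\infty$ indexed by bases of weight vectors of $\Wi$ and $\Wo$. We equip it with the potential $f_\bw$. Its stack of representations of dimension $v+\delta_\infty$ is the quotient of $\fX(v,\bw)$ by $\bbG_m$. So there is a pullback $\tilde\Y^\#(v+\delta_\infty)\to\Y^\#_\bw(v)$.

\begin{theorem}\label{T:DM}
Let $Q$ be symmetric and $v\neq0$.
\begin{enumerate}
\item The complex $\cJ'(v)=\cJ(v)[-\langle v,v\rangle]$ lies in perverse degrees $\geqslant1$. Its perverse cohomology $\cB(v)$ in degree $1$ is the intersection complex of $\fM_0(v)$ if there is a simple representation of dimension $v$, and is zero otherwise.
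\item Let $\fn^\#(v)\subset\Y^\#(v)$ be the subspace coming from $\cB(v)[-1]$. Then $\fn^\#$ is a Lie subalgebra, and the symmetrized product $\Sym(\fn^\#[\sfc])\to\Y^\#$ is invertible.
\item For a symmetric framing $\bw$ and any $v\geqslant 0$, the restriction $\tilde\fn^\#(v+\delta_\infty)\to F^\#_\bw(v)$ is invertible.
\end{enumerate}
\end{theorem}

Parts (a), (b) are in \cite{MR} and \cite{DM}. Part (c) follows from (a), because $\pi$ is birational and small when $\fM(v,\bw)\neq\emptyset$, see \cite{R17}, \cite{COZZ3}. Its inverse is the nonabelian stable envelope of \cite{BD}, \cite{COZZ1}.

\section{Definition of $\bbY$}

\subsection{The stable envelope}\label{sec:stab}
In this subsection $Q$ and the framings $\bw_1$, $\bw_2$ are arbitrary. Write $F_s=F_{\bw_s}$, and enlarge $T$ so that it contains their flavor tori. Laurent series in $u^{-1}$ are always understood weight by weight.

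The torus $\bbG_m$ with parameter $u$ acts on $\fM=\bigsqcup_v\fM(v,\bw_1(u)\oplus\bw_2)$. Its fixed points are the sums $z_1\oplus z_2$ of stable representations framed by $\bw_1(u)$ and $\bw_2$. Consider the normalized restrictions
$$J_{12}=\eu(z_1,z_2)^{-1}\cap\iota^*,\qquad J_{21}=\eu(z_2,z_1)^{-1}\cap\iota^*,$$
with values in $(F_1\otimes F_2)((u^{-1}))$ and $(F_2\otimes F_1)((u^{-1}))$ respectively.

Let $\fL_{12}\subset\fM$ be the attracting set, on which all path maps $\Wi_1\to\Wo_2$ vanish. Let $\Lambda_{12}$ be the $K[u]$-module spanned by the images under $J_{12}$ of the classes in $H_{T\times\bbG_m}(\fM,f_{\bw_1\oplus\bw_2})$ supported on $\fL_{12}$.

A subset of $\fM$ is \emph{bounded} if all $\bbG_m$-invariant regular functions are bounded on it. A closed bounded set meets the fixed locus in a compact set. Define $\Lambda^c_{12}\subset(F^c_1\otimes F^c_2)((u^{-1}))$ as above, with the opposite potential and bounded supports in $\fL_{12}$. Define $\fL_{21}$ and $\Lambda^\#_{21}$ by exchanging the indices. An extension by an unframed subrepresentation does not change the path maps. Hence the action of $\Y^\#$, transported by $J_{12}$ or $J_{21}$, preserves $\Lambda^\#_{12}$ and $\Lambda^\#_{21}$.

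For $\xi\in\Y^\#_{\bw_1}$ set
$$\delta(\xi)=\sum\ \eu(z,y(-u))^{-1}\cap\xi|_{z\oplus y(-u)}\ \in\ (F^\#_1\otimes\Y^\#)((u^{-1})).$$
Here $z$ is stable and framed by $\bw_1$, $y$ is unframed, and the sum is over the dimension of $y$. The term with $y=0$ is the restriction of $\xi$ to the stable locus.

Twisting by $u$, we view $\xi$ as a class for the framing $\bw_1(u)$. Apply Lemma \ref{L:loc} with $\bw'=\bw_1(u)$ and $\bw''=\bw_2$. The only Euler class which occurs is $\eu(y_1,z_2)$, and it is equal to $\eu(y_1,y_2\oplus z_2)/\eu(y_1,y_2)$. Therefore
\begin{equation}\label{Jdelta}
J_{12}(\xi\bullet a)=\delta(\xi)\bullet a,\qquad a\in F^\#_2,
\end{equation}
where on the right $\Y^\#$ acts on $F_2^\#$. The class $\xi\bullet a$ is supported on $\fL_{12}$, and its support is bounded if $\#=c$. So \eqref{Jdelta} belongs to $\Lambda^\#_{12}$.

Let $\cE^\#$ be the set of weight preserving endomorphisms of the right $\Y^\#$-module $F^\#_1\otimes\Y^\#$ which strictly lower the weight of the first factor. They are matrices with entries in $\Y^\#$, so they act on $F^\#_1\otimes F^\#_2$. We pair $F_2^c\otimes F^c_1$ with $F_1\otimes F_2$ by $(b_2\otimes b_1,a_1\otimes a_2)=(b_1,a_1)(b_2,a_2)$.

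\begin{proposition}\label{P:stab}
There is an element $\Theta^\#\in1+u^{-1}\cE^\#[[u^{-1}]]$, depending only on $\bw_1$, such that for each $\bw_2$ the induced operator $\Theta^\#_{12}$ has the following properties.
\begin{enumerate}
\item $\Lambda^\#_{12}=\Theta^\#_{12}\big((F^\#_1\otimes F^\#_2)[u]\big)$.
\item $(\Theta^c_{21}b,\Theta_{12}a)=(b,a)$, and $\Lambda_{12}$ is the dual of the lattice $\Lambda^c_{21}$.
\item $\Theta^\#_{12}$ is the only operator of the form $1+O(u^{-1})$ which maps $F^\#_1\otimes F^\#_2$ into $\Lambda^\#_{12}$.
\item For each $\xi\in\Y^\#_{\bw_1}$, the series $(\Theta^\#)^{-1}\delta(\xi)$ is a polynomial in $u$. In particular, if $\delta(\xi)=a\otimes1+O(u^{-1})$ then $\delta(\xi)=\Theta^\#(a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{P:DM}(a) we can choose a graded section $a\mapsto\tilde a$ of $\Y^\#_{\bw_1}\to F^\#_1$. The map $a\mapsto\delta(\tilde a)$ defines an element $U\in1+\cE^\#((u^{-1}))$. There is a factorization
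$$U=\Theta^\#P,\qquad\Theta^\#\in1+u^{-1}\cE^\#[[u^{-1}]],\qquad P\in1+\cE^\#[u].$$
Indeed, the components which lower the weight by $\gamma>0$ must satisfy
$$\Theta^\#_\gamma+P_\gamma=U_\gamma-\sum_{0<\gamma'<\gamma}\Theta^\#_{\gamma'}P_{\gamma-\gamma'},$$
and this determines them by induction. Since $P^{-1}$ is a polynomial, \eqref{Jdelta} gives the inclusion $\supset$ in (a). The same construction for $\bw_2(-u)\oplus\bw_1$ gives $\Theta^\#_{21}$.

Let $a$ be a class supported on $\fL_{12}$, and $b$ a class for the opposite potential supported on a bounded subset of $\fL_{21}$. On $\fL_{12}\cap\fL_{21}$ all path maps between $\bw_1$ and $\bw_2$ vanish. The other generators of the ring of functions on $\fM_0$ are $\bbG_m$-invariant. As $\pi$ is proper, the two supports meet in a compact set. So $(b,a)$ is a polynomial in $u$. The normal bundle of the fixed locus has the Euler class $\eu(z_1,z_2)\eu(z_2,z_1)$. Thus \eqref{loc} gives $(b,a)=(J_{21}b,J_{12}a)$. We have proved that $\Lambda^c_{21}$ and $\Lambda_{12}$ pair into $K[u]$.

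Now let $a$, $b$ be elements of $F_1\otimes F_2$ and $F^c_2\otimes F^c_1$. Then $(\Theta^c_{21}b,\Theta_{12}a)$ is a polynomial of the form $(b,a)+O(u^{-1})$, so it is equal to $(b,a)$. If a series $a'$ pairs polynomially with $\Lambda^c_{21}$, then $(b,\Theta_{12}^{-1}a')=(\Theta^c_{21}b,a')$ is a polynomial for all $b$. Hence $\Theta_{12}^{-1}a'$ is a polynomial. This proves (b), and (a) for $\#=\emptyset$. The same argument with the two sides exchanged proves (a) for $\#=c$.

For an operator $S$ as in (c), part (a) shows that $(\Theta^\#_{12})^{-1}S$ is a polynomial of the form $1+O(u^{-1})$, hence it is $1$. Finally, by (a) and \eqref{Jdelta}, the negative part of $(\Theta^\#)^{-1}\delta(\xi)$ acts by zero on $F^\#_2$ for every $\bw_2$. So it vanishes by Proposition \ref{P:DM}(b), which proves (d).
\end{proof}

We set $\stab_{12}=J_{12}^{-1}\Theta_{12}$ and $\stab_{21}=J_{21}^{-1}\Theta_{21}$. The support, normalization and degree axioms of \cite{MO}, \cite{COZZ1} imply the two conditions in (c). So, up to the choice of signs, these maps are the stable envelopes defined there.

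\subsection{The Yangian}\label{sec:Y}
Fix a set $\cC$ of symmetric framings without flavor torus. We assume that it is \emph{admissible}, which means that the vectors $\hbar_\bw$ with $\bw\in\cC$ span $K^I$. For instance, if $\chi$ is a nontrivial character of $T$, we may take for each vertex the framing with $\Wi$ a line at this vertex, $\Wo=\Wi\otimes\chi$ and $f_\bw=f$. Nakajima's framings of a tripled quiver are also admissible. So is the set of all symmetric framings if $T\neq\{1\}$. Let $\langle\cC\rangle$ be the set of sums $\bw_1(u_1)\oplus\dots\oplus\bw_n(u_n)$ with $\bw_s\in\cC$.

Fix $\mu\in\bbZ^I$ and a nonempty set $\cS$ of framings of shift $\mu$ which is stable under adding elements of $\langle\cC\rangle$. Let $\bw_1\in\cC$ and let $\bw_2$ run over $\cS$. Given a series $S$ of operators on $F_1\otimes F_2$ and elements $a\in F_1$, $b\in F_1^c$, we get a series $\langle b|S|a\rangle$ of operators on $F_2$. Its coefficients belong to $\prod_{\bw\in\cS}\End(F_\bw)$. We call them the \emph{matrix coefficients} of $S$. Set $R^+=\Theta_{12}$.

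Assume now that $Q$ is symmetric, and identify $F_2\otimes F_1$ with $F_1\otimes F_2$ by the sign rule. Then $J_{21}=R^0J_{12}$, where
$$R^0=D(z_1,z_2),\qquad D(z_1,z_2)=(-1)^{\langle v_1,v_2\rangle}\eu(z_1,z_2)/\eu(z_2,z_1).$$
By \eqref{eu} we have $R^0=u^{\mu\cdot v_1}(1+O(u^{-1}))$. Let $\dagger$ denote the transpose. By Proposition \ref{P:stab}(b), with the indices exchanged, the $R$-matrix $R=\stab_{21}^{-1}\stab_{12}$ has the Gauss decomposition
\begin{equation}\label{Gauss}
R=R^-R^0R^+,\qquad R^-=\Theta_{21}^{-1}=(\Theta^c_{12})^\dagger.
\end{equation}
The operator $R^+-1$ lowers the weight in $F_1$, and $R^--1$ raises it.

\begin{definition}
Let $\bbY$, $\bbY_\pm$, $\bbY_0$ be the $K$-algebras generated by the matrix coefficients of $R$, $R^\pm$, $R^0$, for all $\bw_1\in\cC$. Let $\mo_\pm$ be spanned by the matrix coefficients of the term in $u^{-1}$ of $R^\pm$. The algebra $\bbY_+$ is defined for any quiver.
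\end{definition}

For $\mu\leqslant0$ and $\cC$ the set of all symmetric framings, $\bbY$ is the Yangian of \cite{COZZ2}, up to the sign twist, acting on localized cohomology. For $\mu=0$ the classical $R$-matrix is the sum of the terms in $u^{-1}$ of the three factors of \eqref{Gauss}. Thus $\mo_\pm$ are the two halves of the Lie algebra $\mo$ spanned by its matrix coefficients.

\begin{lemma}\label{L:Y0}
The algebra $\bbY_0$ is generated by the operators $\ch_l(\cV_i)$ and by some polynomials in the central elements $\ch_l(\Wo_i-\Wi_i)$.
\end{lemma}

\begin{proof}
By \eqref{eu} we have
$$R^0=D(V_1,V_2)\cdot\psi_{\bw_1}(u)^{-1}\cdot\eu\Hom_I(\Wo_2-\Wi_2,V_1),$$
where the first factor is computed for the underlying unframed representations and the second one is evaluated on $V_2$. Hence $\langle\bw_1|R^0|\bw_1\rangle=\psi_{\bw_1}(u)^{-1}$. By \eqref{psi}, admissibility and induction on $l$, all $\ch_l(\cV_i)$ belong to the algebra generated by these series. The first two factors are of the form $1+O(u^{-1})$, and their matrix coefficients are polynomials in the $\ch_l(\cV_i)$. The matrix coefficients of the last one are polynomials in the $\ch_l(\Wo_i-\Wi_i)$.
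\end{proof}

\section{Comparison of $\Y$ and $\bbY$}

\subsection{The main theorem}

\begin{theorem}\label{T:main}
Let $(Q,f)$ be a quiver with potential, and let $\cC$, $\mu$, $\cS$ be as in \S\ref{sec:Y}.
\begin{enumerate}
\item The action on the spaces $F_\bw$ is an isomorphism $\Y\to\bbY_+$.
\item If $Q$ is symmetric, the map $\eta\mapsto\eta^\dagger$ is an isomorphism $(\Y^c)^\op\to\bbY_-$, and the multiplication $\bbY_-\otimes\bbY_0\otimes\bbY_+\to\bbY$ is an isomorphism of $K$-vector spaces.
\item If $Q$ is symmetric, these maps restrict to isomorphisms $\fn\to\mo_+$ and $\fn^c\to\mo_-$.
\end{enumerate}
\end{theorem}

For $\bw\in\cC$ and $a\in F^\#_\bw$, let $\Theta^\circ(a)\in\Y^\#[[u^{-1}]]$ be the component of $\Theta^\#(a)$ along $|\bw\rangle$. The theorem rests on the following three propositions.

\begin{proposition}\label{P:key}
Let $Q$ be arbitrary.
\begin{enumerate}
\item The coefficients of the series $\Theta^\circ(a)$ generate the algebra $\Y^\#$.
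\item Each finite dimensional subspace of $\Y^\#$ is mapped injectively by $\ev_\bw$ for some $\bw\in\langle\cC\rangle$. The same then holds for $\ev_{\bw\oplus\bw'}$, for any framing $\bw'$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P:tri}
Let $Q$ be symmetric.
\begin{enumerate}
\item The space $\bbY_-\bbY_0\bbY_+$ is an algebra.
\item The multiplication is injective on $\bbY_-\otimes\bbY_0\otimes\bbY_+$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P:BPS}
Let $Q$ be symmetric. As $\bw_1$ runs over $\cC$, the entries of the term in $u^{-1}$ of $\Theta^\#$ span $\fn^\#$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T:main}]
The matrix coefficients of $R^+$ are the images of the entries of $\Theta$. By Proposition \ref{P:key} these entries generate $\Y$, and $\Y$ acts faithfully on $\prod_{\bw\in\cS}F_\bw$. This proves (a). By \eqref{Gauss}, the same argument for $\#=c$ proves the first claim of (b). These two statements will be used in the proof of Proposition \ref{P:tri}.

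Write $\psi=\psi_{\bw_1}(u)$. The triangularity of $R^\pm$ gives
$$\langle\bw_1|R|\bw_1\rangle=\psi^{-1},\qquad
\langle\bw_1|R|a\rangle=\psi^{-1}\langle\bw_1|R^+|a\rangle,\qquad
\langle b|R|\bw_1\rangle=\langle b|R^-|\bw_1\rangle\,\psi^{-1}.$$
So Proposition \ref{P:key}(a) implies that $\bbY_\pm\subset\bbY$. Since $R^0=(R^-)^{-1}R(R^+)^{-1}$, we also have $\bbY_0\subset\bbY$. Conversely, the matrix coefficients of $R$ belong to $\bbY_-\bbY_0\bbY_+$. Now (b) follows from Proposition \ref{P:tri}, and (c) from Proposition \ref{P:BPS}.
\end{proof}

\subsection{Proof of Proposition \ref{P:key}}
The proof is the same for both values of $\#$, so we omit this symbol.

\subsubsection{Proof of $\mathrm{(a)}$}\label{sec:gen}
Let $\Y'$ be the subalgebra generated by the coefficients of the series $\Theta^\circ(a)$. Fix $v\neq0$ and assume that $\Y'(v')=\Y(v')$ for all $v'<v$. Then $\Y'$ contains all products $\Y(v')\Y(v-v')$ with $0<v'<v$. By admissibility there is $\bw\in\cC$ with $\hbar_\bw\cdot v\neq0$.

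Let $\xi\in\Y^\inv(v)$. Pull it back to the locus in $\fX(v,\bw)$ where the map $V\to\Wo$ vanishes, and push it forward to a class $\xi^+\in\Y_\bw(v)$. The restriction of $\xi^+$ to the stable locus is $a=\ev_\bw(\xi)$. Its restriction to the locus where both framing maps vanish is $\eu\Hom_I(\Wo,V)\cap\xi$. Since $\xi$ is invariant under twists, we get
\begin{equation}\label{xiplus}
\delta(\xi^+)=a\otimes1+\dots+|\bw\rangle\otimes\psi_\bw(u)\,\xi,
\end{equation}
where the dots are terms in $F_\bw(v')\otimes\Y(v-v')$ with $0<v'<v$.

By Proposition \ref{P:stab}(d) we have $\delta(\xi^+)=\Theta(p)$ for a polynomial $p$. The component of $p$ in $F_\bw(v)\otimes1$ is $a\otimes1$. Let $|\bw\rangle\otimes p_0$ be its component of first weight zero. Comparing the components along $|\bw\rangle$, we find that
$$\psi_\bw(u)\,\xi\equiv\Theta^\circ(a)+p_0\quad\text{modulo}\ \sum_{0<v'<v}\Y(v')\,\Y(v-v').$$
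Since $p_0$ is a polynomial, we deduce that $\psi_{\bw,l}\,\xi\in\Y'$ for all $l\geqslant0$.

By \eqref{psi}, the polynomial $\tau_u(\psi_{\bw,l}\,\xi)$ has the leading term $(\hbar_\bw\cdot v)\,u^l\xi$. Hence
$$\psi_{\bw,l}\,\xi\ \in\ (\hbar_\bw\cdot v)\,|v|^{-l}\,\sfc^l\xi+\sum_{k<l}\sfc^k\,\Y^\inv(v).$$
By induction on $l$ and \eqref{inv}, we conclude that $\Y'(v)=\Y(v)$.\qed

\subsubsection{Proof of $\mathrm{(b)}$}
For any framings $\bw_1$, $\bw_2$, Lemma \ref{L:loc} gives
\begin{equation}\label{ev}
\iota^*\ev_{\bw_1(u)\oplus\bw_2}(\xi)=\sum e\cap(\ev_{\bw_1}\otimes\ev_{\bw_2})\big(\xi|_{y_1(u)\oplus y_2}\big),
\end{equation}
where
$$e=\eu\Hom_I(\Wo_1(u),V_2)\cdot\eu\Hom_I(\Wo_2,V_1(u))$$
is invertible. The terms with $y_2=0$ and $y_1=0$ show that the kernel of $\ev_{\bw_1(u)\oplus\bw_2}$ is contained in the kernels of $\ev_{\bw_1}$ and $\ev_{\bw_2}$. If $\bw_1\in\langle\cC\rangle$, the parameter $u$ can be absorbed in the flavor parameters of $\bw_1$. This proves the second claim. It also reduces the first one to the vanishing of
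$$\cK=\bigcap_{\bw\in\langle\cC\rangle}\operatorname{Ker}(\ev_\bw).$$

Assume that $v$ is minimal with $\cK(v)\neq0$. Then $v\neq0$. Let $0\neq\xi\in\cK(v)$. The term $y_2=0$ of \eqref{ev} shows that $\tau_u(\xi)\in\cK(v)[u]$. Replacing $\xi$ by the leading coefficient of this polynomial, we may assume that $\xi\in\Y^\inv(v)$. By minimality, the first claim of (b) holds in all weights $<v$. So \eqref{ev}, for $\bw_1,\bw_2\in\langle\cC\rangle$, gives
$$\xi|_{y_1(u)\oplus y_2}=0\quad\text{whenever }y_1\neq0\text{ and }y_2\neq0.$$

Now take $\bw_1\in\cC$ with $\hbar_{\bw_1}\cdot v\neq0$, and let $\bw_2$ be \emph{any} framing. Only the term $y_1=0$ survives in \eqref{ev}. Therefore
$$J_{12}\big(\ev_{\bw_1(u)\oplus\bw_2}(\xi)\big)=|\bw_1\rangle\otimes\ev_{\bw_2}\big(\psi_{\bw_1}(u)\,\xi\big).$$
The left hand side belongs to $\Lambda_{12}$, because this lattice contains the vacuum and is stable under $\Y$. The operator $\Theta_{12}$ is the identity on $|\bw_1\rangle\otimes F_2$. So Proposition \ref{P:stab}(a) implies that the right hand side is a polynomial in $u$. Its term in $u^{-1}$ gives
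$$(\hbar_{\bw_1}\cdot v)\,\ev_{\bw_2}(\xi)=0.$$
As $\bw_2$ is arbitrary, this contradicts Proposition \ref{P:DM}(b).\qed

\subsection{Proof of Proposition \ref{P:tri}}
Let $\bbY_-(\beta)$ be the image of $\Y^c(\beta)$. By \eqref{smash} and Lemma \ref{L:Y0} we have
$$\bbY_0\bbY_+=\bbY_+\bbY_0,\qquad\bbY_0\bbY_-(\beta)=\bbY_-(\beta)\bbY_0.$$

\subsubsection{Proof of $\mathrm{(a)}$}
Set $\cI_\beta=\sum_{\beta'<\beta}\bbY_-(\beta')\,\bbY_0\,\bbY_+$. It is enough to prove that
\begin{equation}\label{comm}
[\,\bbY_-(\beta)\,,\,\bbY_+\,]\subset\cI_\beta.
\end{equation}
This is clear for $\beta=0$. Assume that it holds for all $\beta'<\beta$. Then $\cI_\beta$ is a $\bbY_+$-bimodule.

Let $\eta\in\Y^c(\beta)$, $\bw_1\in\cC$ and $\bw_2\in\cS$. We compute the action of $\eta$ on $F^c_2\otimes F^c_1$ transported by $J_{21}$. The Euler classes in Lemma \ref{L:loc} and in the definition of $J_{21}$ combine to
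$$\frac{\eu(y_1,z_2)\,\eu(y_2,z_1)\,\eu(z_2,z_1)}{\eu(y_2\oplus z_2,\,y_1\oplus z_1)}
=\frac{(-1)^{\langle\dim y_1,\dim z_2\rangle}\,D(y_1,z_2)}{\eu(y_2,y_1)}.$$
The sign is the one prescribed by the sign rule for moving $y_1$ past $z_2$. Further, we have $D(y_1,z_2)=D(y_1\oplus z_1,z_2)/D(z_1,z_2)$. Write
$$\eu(y_2,y_1(u))^{-1}\cap\eta|_{y_2\oplus y_1(u)}=\sum\eta_2\otimes\eta_1\ \in\ (\Y^c\otimes\Y^c)((u^{-1})).$$
We conclude that, as an operator on $F^c_1\otimes F^c_2$,
\begin{equation}\label{Dr}
J_{21}\,\eta\,J_{21}^{-1}=\sum(1\otimes\eta_2)\,R^0\,(\eta_1\otimes1)\,(R^0)^{-1}.
\end{equation}
The term with $y_1=0$ is $1\otimes\eta$. In all other terms $\eta_2$ has a weight $<\beta$.

Let $X_\eta$ be the transpose of \eqref{Dr}. Then the matrix coefficients of $X_\eta-1\otimes\eta^\dagger$ belong to $\cI_\beta$. The operator \eqref{Dr} preserves $\Lambda^c_{21}$, so $X_\eta$ preserves the dual lattice $\Lambda_{12}$. By Proposition \ref{P:stab}(a),
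\begin{equation}\label{rel}
(R^+)^{-1}X_\eta\,R^+\ \text{is a polynomial in }u.
\end{equation}
Hence, modulo operators with matrix coefficients in $\cI_\beta$, the series $(R^+)^{-1}(1\otimes\eta^\dagger)R^+$ is a polynomial. This series is of the form $1\otimes\eta^\dagger+O(u^{-1})$, so it is congruent to $1\otimes\eta^\dagger$. Multiplying by $R^+$, we see that $\eta^\dagger$ commutes with the matrix coefficients of $R^+$ modulo $\cI_\beta$. These generate $\bbY_+$, and \eqref{comm} follows.\qed

\subsubsection{Proof of $\mathrm{(b)}$}
Let $\bbH\supset\bbY_0$ be the algebra generated by the operators $\ch_l(\cV_i)$ and $\ch_l(\Wo_i-\Wi_i)$. Let $\bbH_d$ be spanned by the products of at most $d$ generators, with $\bbH_{-1}=0$. Assume that a nonzero element $Z\in\Y^c\otimes\bbH\otimes\Y$ acts by zero. Choose a nonzero component
$$Z_{\beta,\alpha}=\sum_k\eta_k\otimes h_k\otimes\xi_k\ \in\ \Y^c(\beta)\otimes\bbH\otimes\Y(\alpha)$$
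with $|\alpha|+|\beta|$ maximal. Let $d$ be minimal such that it belongs to $\Y^c\otimes\bbH_d\otimes\Y$, and take all $h_k$ in $\bbH_d$. By Proposition \ref{P:key}(b), choose $\bw_1,\bw_3\in\langle\cC\rangle$ such that $\ev_{\bw_1}$ is injective on the span of the $\xi_k$ and $\ev_{\bw_3}$ is injective on the span of the $\eta_k$.

Let $\bw_2\in\cS$. Then $\bw=\bw_1\oplus\bw_2\oplus\bw_3$ belongs to $\cS$. The restriction to the fixed points of the torus which scales $\bw_1$ and $\bw_3$ identifies $F^\#_\bw$ with $F^\#_1\otimes F^\#_2\otimes F^\#_3$, after an extension of scalars. Consider the elements
$$a=|\bw_1\rangle\otimes a_2\otimes a_3,\qquad b=b_1\otimes b_2\otimes|\bw_3\rangle,$$
where $a_2$, $b_2$ have the same weight $v$, the weight of $a_3$ is $\beta$, and the weight of $b_1$ is $\alpha$.

By Lemma \ref{L:loc}, the algebras $\Y$ and $\Y^c$ do not lower any of the three weights. So $(\eta b,h\xi a)$ vanishes unless the weights of $\xi$ and $\eta$ are at least $\alpha$ and $\beta$. By maximality, only $Z_{\beta,\alpha}$ contributes to $(b,Za)$, and only through the fixed component of weight $(\alpha,v,\beta)$.

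On this component, Lemma \ref{L:loc} shows that $\xi_ka$ and $\eta_kb$ are equal to
$$\ev_{\bw_1}(\xi_k)\otimes a_2\otimes a_3\quad\text{and}\quad b_1\otimes b_2\otimes\ev_{\bw_3}(\eta_k),$$
up to signs and up to invertible Euler classes which do not depend on $k$. The signs depend on $k$ only through the parities of $\xi_k$ and $\eta_k$, and these are separated by the parities of $b_1$ and $a_3$. Since $b_1$, $b_2$, $a_3$ are arbitrary, \eqref{loc} gives
$$\sum_kh_k\cdot\big(\ev_{\bw_1}(\xi_k)\otimes a_2\otimes\ev_{\bw_3}(\eta_k)\big)=0\quad\text{in }F_1\otimes_KF_2\otimes_KF^c_3.$$

The generators of $\bbH$ are additive with respect to direct sums. So $h_k$ acts here as $1\otimes h_k\otimes1$ plus terms whose middle factor lies in $\bbH_{d-1}$. The identity holds for all $\bw_2\in\cS$ and all $a_2$. We deduce that
$$\sum_k\ev_{\bw_1}(\xi_k)\otimes h_k\otimes\ev_{\bw_3}(\eta_k)=0\quad\text{in }F_1\otimes_K(\bbH_d/\bbH_{d-1})\otimes_KF^c_3.$$
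This contradicts the choice of $d$, $\bw_1$ and $\bw_3$.\qed

\begin{remark}
The proof of (a) uses only the commutation relations of $\bbY_0$ with the two halves and the relations \eqref{rel}. By (b), these relations give a presentation of $\bbY$ as a quotient of the free product of $(\Y^c)^\op$, $\bbY_0$ and $\Y$.
\end{remark}

\subsection{Proof of Proposition \ref{P:BPS}}
Again we omit the symbol $\#$.

\begin{lemma}\label{L:BPS}
Let $Q$ be symmetric and $\xi\in\fn(v)$.
\begin{enumerate}
\item We have $\tau_u(\xi)=\xi$.
\item Let $y_1$, $y_2$ have nonzero dimensions $v_1$, $v_2$ with sum $v$, and set $N=-\langle v_1,v_2\rangle$. The polynomial $\xi|_{y_1\oplus y_2(u)}$ has degree $<N$, and its coefficient of $u^{N-1}$ belongs to $\fn(v_1)\otimes\fn(v_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient of $u^k$ in $\tau_u$ is induced by a morphism $\cJ'(v)\to\cJ'(v)[-2k]$. For $k>0$ the target lies in perverse degrees $>1$. So this morphism vanishes on $\cB(v)[-1]$, which proves (a).

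The direct sum $\oplus:\fM_0(v_1)\times\fM_0(v_2)\to\fM_0(v)$ is finite, so $\oplus_*$ is perverse exact. We have $\dim\fX(v)=\dim\fX(v_1)+\dim\fX(v_2)+2N$. Hence the coefficient of $u^k$ in (b) is induced by a morphism
$$\cB(v)[-1]\longrightarrow\oplus_*\big(\cJ'(v_1)\boxtimes\cJ'(v_2)\big)[2N-2k].$$
The target lies in perverse degrees $\geqslant2+2k-2N$. So the morphism is zero if $k\geqslant N$.

Let $k=N-1$. The target lies in degrees $\geqslant0$, and its perverse cohomology in degree $0$ is $\oplus_*(\cB(v_1)\boxtimes\cB(v_2))$. The morphism factors through the truncation in degrees $\leqslant1$. If $\cB(v)\neq0$, it is a simple perverse sheaf whose support contains the simple representations, and these are not in the image of $\oplus$. So the induced map on the perverse cohomology in degree $1$ is zero. Therefore the morphism factors through $\oplus_*(\cB(v_1)\boxtimes\cB(v_2))$. Applying vanishing cycles and the Thom--Sebastiani isomorphism, we get (b).
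\end{proof}

Let $\bw\in\cC$ and $a\in F_\bw(v)$. By Theorem \ref{T:DM}(c), the class $a$ has a unique lift to $\tilde\fn(v+\delta_\infty)$. Let $\tilde a$ be the image of this lift in $\Y_\bw(v)$. Apply Lemma \ref{L:BPS}(b) to the quiver $\tilde Q$ and to a decomposition $z\oplus y$, with $z$ framed and $y\neq0$ unframed. The integer $N$ is the rank of the virtual bundle \eqref{eu} for the pair $(z,y)$. So $\eu(z,y(-u))=(-u)^N(1+O(u^{-1}))$. Hence
$$\delta(\tilde a)\ \in\ a\otimes1+u^{-1}\,F_\bw\otimes\fn+O(u^{-2}).$$
By Proposition \ref{P:stab}(d) we have
\begin{equation}\label{ThetaBPS}
\Theta(a)=\delta(\tilde a).
\end{equation}
Thus the entries of the term in $u^{-1}$ of $\Theta$ belong to $\fn$.

Conversely, let $\xi\in\fn(v)$ and choose $\bw\in\cC$ with $\hbar_\bw\cdot v\neq0$. Let $\xi^+$ be as in \S\ref{sec:gen}. Define $\xi^-$ in the same way, using the locus where the map $\Wi\to V$ vanishes. The unit class $1_\infty$ of dimension $\delta_\infty$ belongs to $\tilde\fn$. The images of the products $\xi\cdot1_\infty$ and $1_\infty\cdot\xi$ in $\Y_\bw(v)$ are $(-1)^{\langle v,\delta_\infty\rangle}\xi^+$ and $\xi^-$, where the sign comes from our choice of orientation. So $\xi^+-\xi^-$ is, up to a sign, the image of the commutator $[\xi,1_\infty]$. This commutator belongs to $\tilde\fn$ by Theorem \ref{T:DM}(b).

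The class $\xi^-$ vanishes on the stable locus. Hence $\xi^+-\xi^-=\tilde a$ for $a=\ev_\bw(\xi)$. By Lemma \ref{L:BPS}(a) we may apply \eqref{xiplus}, and the component of $\delta(\xi^-)$ along $|\bw\rangle$ is $\xi$. So \eqref{ThetaBPS} gives
$$\Theta^\circ(a)=(\psi_\bw(u)-1)\,\xi=(\hbar_\bw\cdot v)\,\xi\,u^{-1}+O(u^{-2}).$$
Thus $\xi$ is in the span of the entries of the term in $u^{-1}$ of $\Theta$.\qed

\subsection{Integral forms}
Let $Q$ be symmetric. A subscript $\Bbbk$ denotes the cohomology groups before tensoring with $K$. Let $\mo_{+,\Bbbk}$ be the $\Bbbk$-span of the terms in $u^{-1}$ of the series $\langle b|R^+|a\rangle$, for $\bw\in\cC$, $a\in F_{\bw,\Bbbk}$ and $b\in F^c_{\bw,\Bbbk}$. Let $\bbY_{+,\Bbbk}$ be the smallest $\Bbbk$-algebra which contains $\mo_{+,\Bbbk}$ and is stable under the commutators with the $\ch_l(\cV_i)$.

\begin{theorem}\label{T:int}
Assume that for each vertex $i$ the set $\cC$ contains a framing with $\Wi_i\neq0$ and $f_\bw=f$. Then $\mo_{+,\Bbbk}$ is the quotient of $\fn_\Bbbk$ by its torsion. If $\fn_\Bbbk$ is free over $\Bbbk$, then $\Y_\Bbbk\simeq\bbY_{+,\Bbbk}$.
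\end{theorem}

\begin{proof}
The lift $a\mapsto\tilde a$ and the factorization in the proof of Lemma \ref{L:BPS}(b) are given by morphisms of complexes. So, by \eqref{ThetaBPS}, for $a\in F_{\bw,\Bbbk}$ the term in $u^{-1}$ of $\Theta(a)$ comes from classes in the groups
$$H^*_T\big(\fM(v',\bw)\times\fM_0(\gamma),\ \phi_{f_\bw}\bbQ\boxtimes\phi_f\cB(\gamma)\big).$$
Their slant products with $b\in F^c_{\bw,\Bbbk}$ belong to $\fn_\Bbbk$. This gives one inclusion.

Conversely, fix $v$ with $\cB(v)\neq0$, and $\bw\in\cC$ with $f_\bw=f$ and $n=v\cdot\dim\Wi>0$. For $\xi\in\fn_\Bbbk(v)$, let $a$ be the pullback of $\sfc^{n-1}\xi$ to $\fM(v,\bw)$. The term in $u^{-1}$ of $\Theta^\circ(a)$ is, up to a sign, the coefficient of $u^{n-1}$ in the restriction of $\tilde a$ to the representations $y(-u)$ with zero framing maps.

All the steps from $\xi$ to this coefficient are induced by morphisms of complexes. Since $f_\bw$ is pulled back from $\fM_0(v)$, we may push these morphisms forward to $\fM_0(v)$. Their composition is a morphism $\cB(v)[-1]\to\cJ'(v)$ of degree zero. So it is a rational multiple of the inclusion.

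We compute this multiple on the stalk at a simple representation. There the direct images of the constant sheaves of $\fX(v)$ and $\fX(v,\bw)$ have the stalk $\bbQ[t]$, with $\sfc=|v|\,t$. That of $\fM(v,\bw)$ has the stalk $H^*(\mathbb{P}^{n-1})=\bbQ[t]/(t^n)$. The lift $a\mapsto\tilde a$ is a graded section of the projection, so it fixes $t^{n-1}$. The twist by $-u$ replaces $t$ by $t-u$. Hence the multiple is $\pm|v|^{n-1}\neq0$, and $\xi$ belongs to $\mo_{+,\Bbbk}$. By Theorem \ref{T:main}, the kernel of $\fn_\Bbbk\to\mo_{+,\Bbbk}$ is the torsion.

If $\fn_\Bbbk$ is free, the K\"unneth formula and Theorem \ref{T:DM}(b) hold over $\Bbbk$. So $\Y_\Bbbk$ is free and is generated by $\fn_\Bbbk[\sfc]$. The last claim now follows from \eqref{smash} and Theorem \ref{T:main}(a).
\end{proof}

\end{document}
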